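\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\def\q{\mathfrak{q}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathcal{T}}
\def\D{\mathcal{D}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Twisted Alexander polynomials and detection of hyperbolic knots]
{Twisted Alexander polynomials, Zograf infinite product, and detection of hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that each hyperbolic knot is determined, up to mirror image, by finitely many of the Alexander polynomials twisted by symmetric powers of its holonomy. For general hyperbolic 3-manifolds with cusps, these polynomials determine the commensurability class.
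\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the Alexander polynomials twisted by the symmetric powers of the holonomy distinguish any two hyperbolic knots, up to mirror image. They were known to determine the volume, and hence the knot up to finitely many possibilities. We start from the method by which Park \cite{P2} expressed the Reidemeister torsion of a hyperbolic 3-manifold with cusps in terms of volume, modular forms, and the Zograf infinite product.

Three objects appear in the statements. Let $M=\Gamma\backslash\mathbf H^3$ be an oriented hyperbolic 3-manifold of finite volume with $h\ge1$ cusps, where $\Gamma\subset\mathrm{PSL}(2,\C)$. Call a homomorphism $\phi:\Gamma\to\Z$ \emph{admissible} if it is nontrivial on every cusp. Let $\rho^{2(n-1)}$ be the $2(n-1)$-th symmetric power of the holonomy. The first object is the \emph{twisted Alexander polynomial} $\Delta_n(M,\phi;t)$, that is, the Reidemeister torsion of $M$ with coefficients in $t^\phi\otimes\rho^{2(n-1)}$. It is defined up to a factor $\pm t^k$, so its modulus on the unit circle is well defined. When $M$ is the complement of a hyperbolic knot $K\subset S^3$ and $\phi$ is the linking number with $K$, we write $\Delta_{K,n}(t)$.

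The second object is the \emph{Zograf infinite product}, twisted by a unitary character $\chi$ of $\Gamma$:
\begin{equation}\label{e:F}
F_n(M,\chi)=\prod_{[\gamma]}\prod_{m=n}^\infty\big(1-\chi(\gamma)\q_\gamma^m\big),\qquad n\ge3.
\end{equation}
Here $[\gamma]$ runs over the primitive loxodromic conjugacy classes, and $\q_\gamma=e^{-(l_\gamma+i\theta_\gamma)}$, where $l_\gamma+i\theta_\gamma$ is the complex length of $\gamma$.

The third object comes from the cusps. On the $i$-th cusp choose a basis $(\lambda_i,\mu_i)$ of the fundamental group with $\phi(\lambda_i)=0$ and $\phi(\mu_i)=d_i>0$, such that the ratio $\tau_i$ of the translation of $\mu_i$ to that of $\lambda_i$ has positive imaginary part. For $|z|=1$ and $q=e^{2\pi i\tau}$ put
\begin{equation}\label{e:theta}
\vartheta(z,\tau)=q^{\frac1{12}}(1-z)\prod_{m=1}^\infty(1-zq^m)(1-z^{-1}q^m).
\end{equation}

Our main result is the following.

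\begin{theorem}\label{t:main}
Let $K\subset S^3$ be a hyperbolic knot and let $n_0\ge3$. There is an integer $N=N(K,n_0)$ with the following property. If $K'\subset S^3$ is a hyperbolic knot and
\[
|\Delta_{K',n}(\zeta)|=|\Delta_{K,n}(\zeta)|\qquad\text{for all }|\zeta|=1\text{ and }n_0\le n\le N,
\]
then $K'$ is $K$ or its mirror image.
\end{theorem}

The mirror image cannot be excluded, since it satisfies the hypothesis. For other manifolds we have the following.

\begin{theorem}\label{t:comm}
Let $M$, $M'$ be hyperbolic 3-manifolds with cusps, with admissible classes $\phi$, $\phi'$. Suppose that $|\Delta_n(M,\phi;\zeta)|=|\Delta_n(M',\phi';\zeta)|$ for all $|\zeta|=1$ and all large $n$. Then $\Vol(M)=\Vol(M')$, and $M$ and $M'$ have a common finite Riemannian cover on which $\phi=\pm\phi'$. If each has one cusp, their cusp tori are similar.
\end{theorem}

Here commensurability cannot be improved to isometry. Garoufalidis and Reid \cite{GR} construct non-isometric one-cusped Sunada covers of a one-cusped manifold. For a class pulled back from the base, such covers have the same polynomials, because the two permutation representations are equivalent.

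The question of how much these invariants determine has been studied from several sides. M\"uller \cite{Mu12} showed that the torsions of the symmetric powers determine the volume of a closed manifold. He deduced that they determine the manifold up to finitely many possibilities, and pointed out that this argument gives no uniform bound on their number. Menal-Ferrer and Porti \cite{MFP} extended the volume formula to manifolds with cusps, and recovered the complex length spectrum of a closed manifold up to complex conjugation. Goda \cite{Go} and B\'enard, Dubois, Heusener and Porti \cite{BDHP} obtained the volume from the twisted Alexander polynomials. Dunfield, Friedl and Jackson \cite{DFJ} asked whether two knots with the same polynomial for the two-dimensional holonomy must be mutants. Theorem \ref{t:main} does not decide their question, which concerns a single representation. It solves the detection problem for the family of symmetric powers, and shows that this family separates mutants as well. A different way of recognizing hyperbolic manifolds, by finite quotients, is studied by Xu \cite{Xu} and is not used here.

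The proofs rest on two further theorems. The first converts the polynomials into closed geodesics.

\begin{theorem}\label{t:formula}
For admissible $\phi$, $n\ge3$ and $|\zeta|=1$,
\begin{equation}\label{e:formula}
|\Delta_n(M,\phi;\zeta)|=\exp\Big(\frac1\pi\big(n^2-n+\tfrac16\big)\Vol(M)\Big)\,
\Big|F_n(M,\zeta^\phi)\prod_{i=1}^h\vartheta(\zeta^{d_i},\tau_i)\Big|.
\end{equation}
\end{theorem}

This is a twisted form of the main formula of \cite{P2}; note that $\vartheta(z,\tau)/(1-z)\to\eta(\tau)^2$ as $z\to1$. We prove it by Park's argument. We fill the cusps, collect the factors of the short core geodesics into a modular function, and use its transformation law to pass to the limit. The quotient of \eqref{e:formula} for two values of $n$, in which the cusp factors cancel, was obtained earlier in \cite{BDHP}, following \cite{MFP}.

The second theorem converts closed geodesics into the group. Define the \emph{marked trace set}
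\[
S(\Gamma,\phi)=\{(\tr\gamma,\phi(\gamma)):\gamma\in\Gamma\text{ loxodromic}\}\subset\C\times\Z,
\]
where both signs of the trace are included and multiplicities are ignored.

\begin{theorem}\label{t:rigid}
Let $\Gamma,\Gamma_1,\dots,\Gamma_s$ be torsion-free lattices in $\mathrm{PSL}(2,\C)$, with homomorphisms $\phi,\phi_1,\dots,\phi_s$ to $\Z$. Assume that $\phi$ is nonzero on some parabolic element. Then
\[
S(\Gamma,\phi)\subset S(\Gamma_1,\phi_1)\cup\dots\cup S(\Gamma_s,\phi_s)
\]
if and only if $\Gamma$ is a union of finitely many subgroups of finite index, each of which is carried into some $\Gamma_j$ by a conjugation that takes $\phi$ to $\pm\phi_j$.
\end{theorem}

Reid asked whether hyperbolic manifolds with the same length spectrum are commensurable. He proved this for the complex length spectrum of arithmetic 3-manifolds \cite{Re}, and Futer and Millichap \cite{FM} showed that agreement up to a large length is not enough. Theorem \ref{t:rigid} gives a positive answer for manifolds with cusps, arithmetic or not, when the complex lengths are marked by $\phi$. Multiplying by parabolic elements to obtain arithmetic progressions of traces is a known device; see \cite{Sch,GL}. What the marking adds is that an element of another lattice with the same trace and the same value of $\phi$ must also make one long excursion into a cusp.

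Our argument gives no explicit value of $N$, and it needs the marking. So it leaves the following open.

\begin{question}
Can $N$ in Theorem \ref{t:main} be chosen independently of $K$? Is $K$ determined up to mirror image by the numbers $\lim_{\zeta\to1}|\Delta_{K,n}(\zeta)/(1-\zeta)|$?
\end{question}

Section \ref{s:basic} collects the known results that we use. Section \ref{s:closed} proves the analogue of Theorem \ref{t:formula} for closed manifolds, and Section \ref{s:cusp} proves Theorem \ref{t:formula} itself. Section \ref{s:rigid}, which is independent of these, proves Theorem \ref{t:rigid}. Theorems \ref{t:comm} and \ref{t:main} are proved in Section \ref{s:knots}.

\section{Basic materials}\label{s:basic}

All hyperbolic 3-manifolds below are connected, oriented, complete and of finite volume. We put $c_n=\frac1\pi(n^2-n+\frac16)$.

\subsection{Closed geodesics}
The number $\q_\gamma$ is the derivative of $\gamma$ at its attracting fixed point. Thus $\q_{\gamma^{-1}}=\q_\gamma$ and $\tr\gamma=\pm(\q_\gamma^{1/2}+\q_\gamma^{-1/2})$. The classes $[\gamma]$ and $[\gamma^{-1}]$ are distinct, and both occur in \eqref{e:F}. We need a standard estimate.

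\begin{lemma}\label{l:count}
There is a universal constant $C_0$ such that the number of primitive loxodromic classes with $l_\gamma\le x$ is at most $C_0\Vol(M)e^{2x}$, for every $M$ and every $x\ge0$.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be a Margulis constant. A primitive closed geodesic that misses the thick part is the core of a Margulis tube, and there are $O(\Vol(M))$ tubes. The thick part is covered by $O(\Vol(M))$ balls of radius $\varepsilon$ centered in it. A closed geodesic of length at most $x$ that meets one of these balls is represented by an element moving a fixed lift of the center by at most $x+2\varepsilon$. The orbit of this lift is $\varepsilon$-separated, so there are $O(e^{2x})$ such elements.
\end{proof}

Partial summation gives
\begin{equation}\label{e:tail}
\sum_{[\gamma]:\ l_\gamma>x}|\q_\gamma|^3\le3C_0\Vol(M)e^{-x}\qquad(x\ge0).
\end{equation}
Hence \eqref{e:F} converges absolutely, is nonzero, and is continuous in $\chi$. It tends to $1$ as $n\to\infty$.

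\subsection{Hyperbolic Dehn surgery}
Let $M_j$ be the closed manifold obtained by filling the $i$-th cusp of $M$ along $\lambda_i\mu_i^j$, for every $i$. The core of the $i$-th solid torus is represented by $\mu_i$. We use the following form of Thurston's theorem \cite{Th,NZ}.

\begin{theorem}\label{t:dehn}
For large $j$ the manifold $M_j$ is hyperbolic, and $\Vol(M_j)\to\Vol(M)$. The holonomies $\rho_j:\Gamma\to\pi_1(M_j)\to\mathrm{PSL}(2,\C)$ can be chosen to converge to the inclusion, and they have the following properties.
\begin{enumerate}
\item[(a)] The pair $\rho_j(\lambda_i),\rho_j(\mu_i)$ is conjugate to the pair $w\mapsto e^{u_{ij}}w$, $w\mapsto e^{v_{ij}}w$, where $u_{ij}+jv_{ij}=2\pi\sqrt{-1}$ and $\tau_{ij}:=v_{ij}/u_{ij}\to\tau_i$.
\item[(b)] Suppose that $x$ is not the length of a closed geodesic of $M$. For large $j$, $\rho_j$ maps the primitive loxodromic classes of $\Gamma$ of length less than $x$ bijectively onto those of $\pi_1(M_j)$ of length less than $x$, other than the classes of the $\mu_i^{\pm1}$.
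\end{enumerate}
\end{theorem}

Part (b) follows from geometric convergence, since a closed geodesic of bounded length other than a core cannot enter deeply into the filling tubes; see \cite[Section 6]{MFP} and \cite{BDHP}.

\subsection{Reidemeister torsion}
Let $\alpha$ be an acyclic representation of the fundamental group of a finite complex $X$, with $|\det\alpha|=1$. Then the modulus $|\T(X,\alpha)|$ of the Reidemeister torsion is well defined, and it is continuous on the set of such $\alpha$. We follow \cite{Tu}, so that a circle with holonomy $A$ has torsion $\det(1-A)^{-1}$. This is the inverse of the convention in \cite{Mu12,P2}. A manifold with cusps is replaced by its compact core.

Let $\alpha$ be such a representation of $\pi_1(M_j)$, and suppose that no $\alpha(\mu_i)$ has the eigenvalue $1$. Then $\alpha$ is acyclic on the solid tori and on their boundaries, hence on $M$, and the Mayer--Vietoris formula reads
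\begin{equation}\label{e:MV}
|\T(M,\alpha)|=|\T(M_j,\alpha)|\prod_{i=1}^h|\det(1-\alpha(\mu_i))|.
\end{equation}

If $\phi$ is admissible, $|\zeta|=1$ and $\zeta^{d_i}\ne1$ for all $i$, then $\zeta^\phi\otimes\rho^{2(n-1)}$ is acyclic on $M$ \cite[Section 2]{BDHP}. In this case
\begin{equation}\label{e:special}
|\Delta_n(M,\phi;\zeta)|=|\T(M,\zeta^\phi\otimes\rho^{2(n-1)})|.
\end{equation}
The polynomials of \cite{BDHP} are ours divided by $\prod_i(t^{d_i}-1)$.

\subsection{Ruelle and Selberg zeta functions}
Let $M$ be closed and let $\chi$ be a unitary character of $\Gamma$. For $k\in\Z$, $n\ge3$ and $\re s$ large, put
\begin{align*}
Z_k(s)&=\prod_{[\gamma]}\prod_{a,b\ge0}\Big(1-\chi(\gamma)\,(\q_\gamma/|\q_\gamma|)^k\,\q_\gamma^a\,\bar\q_\gamma^{\,b}\,|\q_\gamma|^{s+1}\Big),\\
R_n(s)&=\prod_{[\gamma]}\prod_{|m|<n}\big(1-\chi(\gamma)\q_\gamma^m|\q_\gamma|^s\big).
\end{align*}
The second is the Ruelle zeta function of $\chi\otimes\rho^{2(n-1)}$. By \cite[Theorems 3.15 and 3.18]{BO}, $Z_k$ extends meromorphically to $\C$, and for real $s$
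\begin{equation}\label{e:FE}
|Z_{-k}(-s)|=\exp\Big(\frac{\Vol(M)}\pi\big(k^2s-\tfrac13s^3\big)\Big)|Z_k(s)|.
\end{equation}
For the normalization see \cite[Section 3]{Mu12}. The representation $\chi\otimes\rho^{2(n-1)}$ is acyclic, $R_n$ is regular at $0$, and
\begin{equation}\label{e:fried}
|R_n(0)|=|\T(M,\chi\otimes\rho^{2(n-1)})|^{-2}.
\end{equation}
This combines the Cheeger--M\"uller theorem \cite{Mu93} with Wotzke's theorem (see \cite{Mu12}), which is extended to unitary twists in \cite{BDHP}.

\subsection{Siegel functions}
Up to a constant of modulus one, $\vartheta(e^{2\pi ix},\tau)$ is the Siegel function $g_{(0,x)}(\tau)$. For $a\in\mathbb Q^2\setminus\Z^2$, the function $|g_a|$ depends only on $a$ modulo $\Z^2$, and $|g_a(A\tau)|=|g_{aA}(\tau)|$ for $A\in\mathrm{SL}(2,\Z)$ \cite[Chapter 2, \S1]{KL}. Taking $A=\left(\begin{smallmatrix}1&0\\j&1\end{smallmatrix}\right)$ gives
\begin{equation}\label{e:modular}
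\Big|\vartheta\Big(z,\frac{\tau}{j\tau+1}\Big)\Big|=|\vartheta(z,\tau)|\qquad\text{if }z^j=1.
\end{equation}

\section{Case of closed hyperbolic 3-manifolds}\label{s:closed}

For trivial $\chi$, the following formula is in \cite{P1,P2}.

\begin{theorem}\label{t:closed}
Let $M$ be closed, let $\chi$ be a unitary character, and let $n\ge3$. Then
\[
|\T(M,\chi\otimes\rho^{2(n-1)})|=e^{c_n\Vol(M)}\,|F_n(M,\chi)|.
\]
\end{theorem}

\begin{proof}
For $k\in\Z$ and $\re s$ large, comparison of the factors gives
\[
P_k(s):=\prod_{[\gamma]}\prod_{m=k}^\infty\big(1-\chi(\gamma)\q_\gamma^m|\q_\gamma|^s\big)=\frac{Z_k(s+k-1)}{Z_{k-1}(s+k)}.
\]
So $P_k$ is meromorphic on $\C$, and $R_n=P_{1-n}/P_n$. The product for $P_n$ converges absolutely near $s=0$, and $P_n(0)=F_n(M,\chi)\ne0$. Apply \eqref{e:FE} to the numerator and the denominator of
\[
P_{1-n}(s)=\frac{Z_{1-n}(s-n)}{Z_{-n}(s+1-n)}.
\]
For real $s$ this gives $|P_{1-n}(s)|=e^{E(s)\Vol(M)/\pi}|P_n(-s)|^{-1}$, where $E$ is a polynomial with
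\[
E(0)=\Big((n-1)^2n-\frac{n^3}3\Big)-\Big(n^2(n-1)-\frac{(n-1)^3}3\Big)=-2\big(n^2-n+\tfrac16\big).
\]
Therefore $|R_n(0)|=e^{-2c_n\Vol(M)}|F_n(M,\chi)|^{-2}$, and \eqref{e:fried} finishes the proof.
\end{proof}

\section{Case of hyperbolic 3-manifolds with cusps}\label{s:cusp}

We prove Theorem \ref{t:formula}. The function $\Delta_n$ is rational, and the right side of \eqref{e:formula} is continuous in $\zeta$. So it is enough to treat a dense set of $\zeta$, and we take $\zeta$ of prime order $p$ not dividing $d_1\cdots d_h$. Put $\chi=\zeta^\phi$ and $z_i=\zeta^{d_i}\ne1$, and let $j\to\infty$ through multiples of $p$. Then $\chi(\lambda_i\mu_i^j)=1$, so $\chi$ is a character of $\pi_1(M_j)$. Let $\alpha_j$ be the tensor product of $\chi$ with the $2(n-1)$-th symmetric power of $\rho_j$.

By Theorem \ref{t:dehn}(a), the $i$-th core geodesic has parameter
\[
q_{ij}=e^{v_{ij}}=\exp\big(2\pi\sqrt{-1}\,\tilde\tau_{ij}\big),\qquad\tilde\tau_{ij}=\frac{\tau_{ij}}{j\tau_{ij}+1}.
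\]
Thus $|q_{ij}|<1$ and $|q_{ij}|\to1$. The eigenvalues of $\alpha_j(\mu_i)$ are the numbers $z_iq_{ij}^m$ with $|m|<n$, and none of them equals $1$. By \eqref{e:MV} and Theorem \ref{t:closed},
\begin{equation}\label{e:c1}
|\T(M,\alpha_j)|=e^{c_n\Vol(M_j)}|F_n(M_j,\chi)|\prod_{i=1}^h\prod_{|m|<n}|1-z_iq_{ij}^m|.
\end{equation}
Separating the classes of the $\mu_i^{\pm1}$ from the others, write
\begin{equation}\label{e:c2}
F_n(M_j,\chi)=F^{(j)}\prod_{i=1}^h\prod_{m=n}^\infty(1-z_iq_{ij}^m)(1-z_i^{-1}q_{ij}^m).
\end{equation}
Theorem \ref{t:dehn}(b) and the uniform estimate \eqref{e:tail} show that $F^{(j)}\to F_n(M,\chi)$.

Since $|1-zq^{-m}|=|q|^{-m}|1-z^{-1}q^m|$, the factors in \eqref{e:c1} are the ones needed to complete the product in \eqref{e:c2} to \eqref{e:theta}. We obtain
\[
|\T(M,\alpha_j)|=e^{c_n\Vol(M_j)}\,|F^{(j)}|\prod_{i=1}^h|q_{ij}|^{-\frac12(n^2-n+\frac16)}\,|\vartheta(z_i,\tilde\tau_{ij})|.
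\]
The point $\tilde\tau_{ij}$ tends to the real axis. However, $z_i^j=1$, so \eqref{e:modular} gives
\[
|\vartheta(z_i,\tilde\tau_{ij})|=|\vartheta(z_i,\tau_{ij})|\longrightarrow|\vartheta(z_i,\tau_i)|.
\]
Finally $|\T(M,\alpha_j)|\to|\Delta_n(M,\phi;\zeta)|$, by \eqref{e:special} and continuity of the torsion. This proves Theorem \ref{t:formula}. \qed

\section{Rigidity of marked traces}\label{s:rigid}

In this section every lattice is replaced by its preimage in $G=\mathrm{SL}(2,\C)$, with $\phi(-1)=0$. We identify a pair $(\Gamma,\phi)$ with its graph $L=\{(\gamma,\phi(\gamma))\}$, a subgroup of $G\times\R$, and call it a \emph{marked lattice}. The group $G$ acts on marked lattices by conjugation in the first factor. The operator norm on $G$ satisfies $\|X\|=e^{d(o,Xo)/2}$, where $o\in\mathbf H^3$ is the point fixed by $\mathrm{SU}(2)$.

\subsection{Frames}
Put $u(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$, and for $g\in G$ put
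\[
u_g(z)=\big(gu(z)g^{-1},\re z\big)\in G\times\R,\qquad\Lambda_L(g)=\{z\in\C:u_g(z)\in L\}.
\]
The group $\Lambda_L(g)$ is discrete. We call $g$ a \emph{frame} of $L$ if $\Lambda_L(g)$ is a lattice in $\C$. In that case $g\infty$ is a parabolic fixed point with stabilizer $\pm gu(\Lambda_L(g))g^{-1}$, and $\phi$ is nontrivial on this stabilizer.

Every nonzero real linear form on $\C$ is $z\mapsto\re(\beta z)$ for a unique $\beta\in\C^*$. Hence every parabolic fixed point whose stabilizer is not killed by $\phi$ has the form $g\infty$ for a frame $g$, and $g$ is unique up to $g\mapsto\pm gu(y)$. Choose one frame $g_i$ for each cusp on which $\phi$ is nontrivial. Then the frames of $L$ are exactly the elements
\begin{equation}\label{e:frames}
\gamma g_iu(y),\qquad\gamma\in\Gamma,\ y\in\C,\qquad\text{and}\qquad\Lambda_L(\gamma g_iu(y))=\Lambda_L(g_i).
\end{equation}
Here $y$ may be taken in a fixed bounded fundamental domain of $\Lambda_L(g_i)$.

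For $X=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$ write $c(X)=c$. If $c\ne0$, put $p(X)=a/c$ and $r(X)=d/c$. These three numbers determine $X$, and $\tr X=c(X)(p(X)+r(X))$. It follows that if $c(X)=c(X')\ne0$ and $\tr X=\tr X'$, then
\begin{equation}\label{e:conj}
X=u(y)X'u(-y),\qquad y=p(X)-p(X')=r(X')-r(X).
\end{equation}
If $c(A)c(B)=0$, then $c(Au(w)B)$ does not depend on $w$. Otherwise put $\xi=w+r(A)+p(B)$. For $X=Au(w)B$ and $\xi\neq0$, multiplying out gives
\begin{equation}\label{e:product}
c(X)=c(A)c(B)\,\xi,\qquad p(X)=p(A)-\frac1{c(A)^2\xi},\qquad r(X)=r(B)-\frac1{c(B)^2\xi}.
\end{equation}

Finally put $X^*=\left(\begin{smallmatrix}d&b\\c&a\end{smallmatrix}\right)=JX^{-1}J^{-1}$, where $J=\mathrm{diag}(i,-i)$. This operation reverses products, fixes $u(z)$, preserves $c$ and the trace, and exchanges $p$ and $r$. The marked lattice $L^*=\{(\gamma^*,k):(\gamma,k)\in L\}$ is conjugate to $(\Gamma,-\phi)$. If $1$ is a frame of $L$, then it is a frame of $L^*$.

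\subsection{Two lemmas}
The first lemma says that $\phi(\gamma)$ can be as large as $\|\gamma\|$ only if $\gamma$ makes a single long excursion into a cusp.

\begin{lemma}\label{l:excursion}
Let $L$ be a marked lattice and let $C>0$. There are finitely many triples $(g,g',e)$, with $g,g'$ frames of $L$ and $e\in\Z$, such that all but finitely many $(\gamma,k)\in L$ with $\|\gamma\|\le C|k|$ satisfy
\[
\gamma=g\,u(w)\,g'^{-1},\qquad k=e+\re w
\]
for one of these triples and some $w\in\C$.
\end{lemma}

\begin{proof}
Choose a $\Gamma$-invariant family of disjoint open horoballs at the parabolic fixed points, none containing $o$. Let $f$ be a smooth function on $\mathbf H^3$ with $f(\gamma x)=f(x)+\phi(\gamma)$. The complement of the horoballs has compact quotient, so $|df|\le C_1$ on it for some $C_1$.

Let $D=d(o,\gamma o)$. The geodesic from $o$ to $\gamma o$ meets the horoballs in segments of lengths $D_1\ge D_2\ge\cdots$; put $D_1=0$ if there are none. Replace each segment by the horospherical segment with the same endpoints, which has length $2\sinh(D_i/2)$. This length is at most $e^{D_1/2}$ for $i=1$, and at most $D_ie^{D_1/2}$ for every $i$. Integrating $df$ along the new path gives
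\[
|\phi(\gamma)|\le C_1e^{D_1/2}(1+D-D_1).
\]
If $e^{D/2}=\|\gamma\|\le C|\phi(\gamma)|$, then $e^{(D-D_1)/2}\le CC_1(1+D-D_1)$. Hence $D-D_1\le R$, for a constant $R$ independent of $\gamma$.

Discard the finitely many $\gamma$ with $D\le R$. For each remaining $\gamma$, some horoball $B$ lies within distance $R$ of both $o$ and $\gamma o$. Only finitely many horoballs lie within distance $R$ of $o$. So $B=\sigma B_i$ and $\gamma^{-1}B=\sigma'B_i$, where the $B_i$ represent the orbits of horoballs and $\sigma,\sigma'$ belong to a fixed finite subset of $\Gamma$. Then $\sigma^{-1}\gamma\sigma'$ stabilizes $B_i$.

If $\phi$ kills the stabilizer of $B_i$, then $\phi(\gamma)$ is bounded, so $\|\gamma\|$ is bounded. This accounts for finitely many $\gamma$. Otherwise we may assume that $B_i$ is centered at $g_i\infty$. Then $\gamma=\pm\sigma g_iu(w)(\sigma'g_i)^{-1}$ and $\phi(\gamma)=\phi(\sigma)-\phi(\sigma')+\re w$ for some $w\in\Lambda_L(g_i)$.
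\end{proof}

Let $\Lambda\subset\C$ be a lattice. We say that a statement holds for \emph{generic} $z\in\Lambda$ if it holds for all $z\in\Lambda$ in the sector $\re z\ge|z|/2$, outside a finite union of real affine lines. In particular, generic $z$ may be assumed large. No finite union of lines contains all points of the sector that lie in a given finite-index subgroup of $\Lambda$.

\begin{lemma}\label{l:cover}
Let $g\in G$ and $x\in G\times\R$, and let $L_1,\dots,L_m$ be marked lattices. Suppose that $u_g(z)x\in L_1\cup\dots\cup L_m$ for generic $z\in\Lambda$. Then some $L_i$ contains $x$ and has $g$ as a frame.
\end{lemma}

\begin{proof}
The set $S_i=\{z\in\Lambda:u_g(z)x\in L_i\}$ is either empty or a coset of $\Lambda_i=\Lambda\cap\Lambda_{L_i}(g)$. If $\Lambda_i$ has infinite index in $\Lambda$, then $S_i$ lies on a line. Let $\Lambda_0$ be the intersection of $\Lambda$ and all $\Lambda_i$ of finite index. Choose $z\in\Lambda_0$ in the sector, off these lines and off the exceptional lines of the hypothesis. Then $z\in S_i$ for some $i$ such that $\Lambda_i$ has finite index. So $g$ is a frame of $L_i$. Also $z\in\Lambda_0\subset\Lambda_i$, so $u_g(z)\in L_i$ and therefore $x\in L_i$.
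\end{proof}

\subsection{Proof of Theorem \ref{t:rigid}}
The ``if'' part holds because $\gamma$ and $\gamma^{-1}$ have the same trace. We prove the converse. Let $L=(\Gamma,\phi)$. After a conjugation, $1$ is a frame of $L$. Put $\Lambda=\Lambda_L(1)$, and fix $g\in\Gamma$ with $c(g)\ne0$. By \eqref{e:frames}, $g$ is also a frame of $L$, and $\Lambda_L(g)=\Lambda$.

Call the $2s$ marked lattices $(\Gamma_j,\pm\phi_j)$ the \emph{models}, and let $\D$ be the set of all their conjugates. Let $\D_1\subset\D$ consist of those with frame $1$, and let $\D_2\subset\D_1$ consist of those that also have frame $g$. The set $\D_1$ is stable under $*$ and under conjugation by every $u(y)$. By \eqref{e:frames}, each member of $\D_1$ has the form
\begin{equation}\label{e:D1}
x^{-1}L'x,\qquad x=g_iu(y_0),
\end{equation}
where $L'$ is a model, $g_i$ is one of its finitely many chosen frames, and $y_0$ lies in a fixed bounded set.

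\medskip
\noindent\emph{Step 1. Every $(\gamma,k)\in L$ with $c(\gamma)\ne0$ lies in a member of $\D_1$.}

For $z\in\Lambda$ put $X=u(z)\gamma$. Then $(X,k+\re z)\in L$ and $\tr X=\tr\gamma+c(\gamma)z$. For generic $z$ the element $X$ is loxodromic, so some model $L'$ contains an element $(\delta,k+\re z)$ with $\tr\delta=\tr X$. All closed geodesics of a finite-volume manifold meet a fixed compact set, and $e^{l_\delta/2}\le|\tr\delta|+1$. After conjugating $\delta$ within its lattice, we may therefore assume that
\[
\|\delta\|\le C_2(|\tr\delta|+1)\le C\,|k+\re z|,
\]
with constants independent of the generic $z$.

By Lemma \ref{l:excursion}, for generic $z$ we have $\delta=g'u(w)g''^{-1}$ with frames $g',g''$ of $L'$. Put $L''=g'^{-1}L'g'\in\D_1$ and $Y=g''^{-1}g'$. Then $(u(w)Y,k+\re z)\in L''$, and
\begin{equation}\label{e:s1}
\tr Y+c(Y)w=\tr\gamma+c(\gamma)z,\qquad e+\re w=k+\re z.
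\end{equation}
The triple $(L'',Y,e)$ belongs to a finite list that does not depend on $z$.

A triple with $c(Y)=0$ occurs for at most one $z$. If $c(Y)\neq0$, eliminating $w$ from \eqref{e:s1} shows that $\re\big((c(\gamma)/c(Y)-1)z\big)$ is a constant depending only on the triple. So a triple with $c(Y)\ne c(\gamma)$ occurs only for $z$ on a line. Hence $c(Y)=c(\gamma)$ for generic $z$. By \eqref{e:conj},
\[
X=u(y)\big(u(w)Y\big)u(-y),\qquad y=r(Y)-r(\gamma).
\]
Thus, for generic $z$, the element $u_1(z)(\gamma,k)$ lies in one of finitely many members $u(y)L''u(-y)$ of $\D_1$. Lemma \ref{l:cover} completes Step 1.

\medskip
\noindent\emph{Step 2. Every $(\gamma,k)\in L$ with $c(g^{-1}\gamma)\ne0$ lies in a member of $\D_2$.}

Put $h=g^{-1}\gamma$, and for $z\in\Lambda$ put $X=gu(z)h$. Then $(X,k+\re z)=u_g(z)(\gamma,k)\in L$, and $c(X)\ne0$ for generic $z$. By Step 1, this element lies in a marked lattice of the form \eqref{e:D1}, which may depend on $z$. As $x$ stays in a compact set, $\|xXx^{-1}\|\le C|k+\re z|$ for generic $z$, with $C$ independent of $z$.

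Apply Lemma \ref{l:excursion} to $xXx^{-1}$ in the model $L'$, and conjugate by $g_i^{-1}$. For generic $z$ we obtain $L''=g_i^{-1}L'g_i\in\D_1$ and a matrix $X'=u(y_0)Xu(-y_0)$ of the form $X'=Au(w)B$, such that
\begin{equation}\label{e:s2}
(X',k+\re z)\in L'',\qquad c(X')=c(X),\qquad\tr X'=\tr X,\qquad e+\re w=k+\re z.
\end{equation}
The quadruple $(L'',A,B,e)$ belongs to a finite list that does not depend on $z$. From now on we use only \eqref{e:s2}.

Put $\xi=z+r(g)+p(h)$, so that $c(X)=c(g)c(h)\xi$. A quadruple with $c(A)c(B)=0$ occurs for at most one $z$. For the others, \eqref{e:product} and \eqref{e:s2} give
\[
c(A)c(B)\big(w+r(A)+p(B)\big)=c(g)c(h)\,\xi.
\]
As in Step 1, this equation and the last one in \eqref{e:s2} confine $z$ to a line unless $c(A)c(B)=c(g)c(h)$. So for generic $z$ these two products are equal, and $w+r(A)+p(B)=\xi$. Dividing the equality of traces by $c(X)$ now gives
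\[
p(A)+r(B)-\frac{c(A)^{-2}+c(B)^{-2}}{\xi}=p(g)+r(h)-\frac{c(g)^{-2}+c(h)^{-2}}{\xi}.
\]
A quadruple for which the two numerators differ occurs for at most one $z$. Hence, for generic $z$, the pairs $(c(A)^{-2},c(B)^{-2})$ and $(c(g)^{-2},c(h)^{-2})$ have the same sum and the same product. They therefore agree up to order.

Replacing $(L'',A,B)$ by $(L''^*,B^*,A^*)$ replaces $X'$ by $X'^*$. This preserves \eqref{e:s2} and the value of $w+r(A)+p(B)$, and it exchanges $c(A)$ and $c(B)$. After doubling the finite list, we may thus assume that $c(A)^2=c(g)^2$. Then \eqref{e:conj} and \eqref{e:product} give
\[
X=u(y)X'u(-y),\qquad y=p(X)-p(X')=p(g)-p(A).
\]
So $y$ takes only finitely many values. For generic $z$, the element $u_g(z)(\gamma,k)$ therefore lies in one of finitely many members of $\D_1$. By Lemma \ref{l:cover}, one of these contains $(\gamma,k)$ and has $g$ as a frame. This completes Step 2.

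\medskip
\noindent\emph{Step 3. The set $\D_2$ is finite.}

Write a member of $\D_2$ in the form \eqref{e:D1}. Then $xg$ is a frame of $L'$. By \eqref{e:frames},
\[
g_iu(y_0)g=\delta g_{i'}u(y_1),
\]
with $\delta$ in the lattice of $L'$ and $y_1$ in a fixed bounded set. So $\delta$ lies in a fixed compact set, and there are finitely many possibilities for $(L',i,i',\delta)$. Evaluating at $\infty$ gives $y_0+p(g)=g_i^{-1}\delta g_{i'}\infty$, which determines $y_0$.

\medskip
\noindent\emph{Step 4. Conclusion.}

The elements $(\gamma,k)\in L$ with $c(g^{-1}\gamma)=0$ form one coset of the stabilizer of $\infty$, which has infinite index. By Steps 2 and 3, $L$ is the union of this coset and finitely many subgroups $L\cap L''$ with $L''\in\D_2$. A lemma of B.~H.~Neumann \cite{Ne} says that if a group is a finite union of cosets of subgroups, then the cosets of subgroups of infinite index can be omitted. Hence $L$ is the union of those $L\cap L''$ that have finite index in $L$. Each $L''$ is conjugate to some $(\Gamma_j,\pm\phi_j)$, and Theorem \ref{t:rigid} follows. \qed

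\section{Case of hyperbolic knots}\label{s:knots}

\subsection{Recovery of the marked traces}
Dividing \eqref{e:formula} for $n+1$ by \eqref{e:formula} for $n$ gives
\begin{equation}\label{e:ratio}
\left|\frac{\Delta_{n+1}(M,\phi;\zeta)}{\Delta_n(M,\phi;\zeta)}\right|
=\exp\Big(\frac{2n}\pi\Vol(M)\Big)\prod_{[\gamma]}\big|1-\zeta^{\phi(\gamma)}\q_\gamma^n\big|^{-1}
\end{equation}
whenever all $\zeta^{d_i}\ne1$. Let $w(q,k)$ be the sum of $1/m$ over the pairs $([\gamma],m)$ with $[\gamma]$ primitive, $m\ge1$, $\q_\gamma^m=q$ and $m\phi(\gamma)=k$. Then $w(q,k)=w(q,-k)$. Moreover $w(q,k)>0$ exactly when $(q^{1/2}+q^{-1/2},k)\in S(\Gamma,\phi)$, for $0<|q|<1$.

We use primes for the objects attached to $M'$. We write $\bar\Gamma'$ for the complex conjugate of $\Gamma'$, which uniformizes $M'$ with the opposite orientation.

\begin{proposition}\label{p:recover}
Under the hypothesis of Theorem \ref{t:comm}, $\Vol(M)=\Vol(M')$ and
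\begin{equation}\label{e:incl}
S(\Gamma,\phi)\subset S(\Gamma',\phi')\cup S(\bar\Gamma',\phi').
\end{equation}
\end{proposition}

\begin{proof}
Put $W(q,k)=w(q,k)+w(\bar q,k)$. The logarithm of the right side of \eqref{e:ratio} is
\[
\frac{2n}\pi\Vol(M)+\frac12\sum_{q,k}W(q,k)\,\zeta^kq^n.
\]
By \eqref{e:tail}, the sum converges absolutely and tends to $0$ as $n\to\infty$. So the volumes agree. Comparing Fourier coefficients in $\zeta$, we find $n_1\ge3$ such that
\[
\sum_q\big(W(q,k)-W'(q,k)\big)q^n=0\qquad\text{for all }k\in\Z\text{ and }n\ge n_1.
\]
The values of $q$ that occur accumulate only at $0$. Hence, for each $k$, the series
\[
\sum_q\big(W(q,k)-W'(q,k)\big)\frac{q^{n_1}}{1-qx}
\]
defines a meromorphic function of $x\in\C$. Its Taylor series at $0$ vanishes, so its residue at each point $1/q$ vanishes. Thus $W=W'$. In particular, $w(q,k)>0$ implies that $w'(q,k)>0$ or $w'(\bar q,k)>0$, which is \eqref{e:incl}.
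\end{proof}

\begin{proof}[Proof of Theorem \ref{t:comm}]
By Proposition \ref{p:recover} and Theorem \ref{t:rigid}, a finite-index subgroup of $\Gamma$ is conjugate into $\Gamma'$ or $\bar\Gamma'$, with $\phi$ corresponding to $\pm\phi'$. The image is a lattice, so it has finite index. This gives the common cover.

Now suppose that $M$ and $M'$ have one cusp each. Letting $n\to\infty$ in \eqref{e:formula} gives $|\vartheta(\zeta^{d_1},\tau_1)|=|\vartheta(\zeta^{d_1'},\tau_1')|$ on the unit circle. Comparing zeros shows that $d_1=d_1'$. By \eqref{e:theta}, the constant Fourier coefficient of $\log|\vartheta(z,\tau)|$ is $\frac1{12}\log|q|$, and the coefficient of $z$ is $-\frac12(1-|q|^2)|1-q|^{-2}$. These determine $q$ up to complex conjugation. Hence $\tau_1'\equiv\tau_1$ or $-\bar\tau_1$ modulo $\Z$.
\end{proof}

\subsection{From commensurability to isometry}

\begin{proposition}\label{p:knots}
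Let $M$ and $M'$ be the complements of hyperbolic knots $K$ and $K'$, and let $\phi$, $\phi'$ be the linking numbers. If \eqref{e:incl} holds, then $M$ is a finite Riemannian cover of $M'$.
\end{proposition}

\begin{proof}
We use the notation of Section \ref{s:rigid}, with $L=(\Gamma,\phi)$. Let $\mu$ be a meridian, lifted with trace $2$. Then $(\mu,1)=u_g(m)$ for a frame $g$ of $L$ and some $m\in\C$. By Theorem \ref{t:rigid}, there is a conjugate $L''$ of $(\Gamma',\pm\phi')$ or $(\bar\Gamma',\pm\phi')$ that contains $(\mu,1)$ and meets $L$ in a subgroup of finite index.

Because the index is finite, every frame of $L$ is a frame of $L''$. Because $M'$ has only one cusp, \eqref{e:frames} shows that $\Lambda_{L''}$ takes the same value on all frames of $L''$. Therefore $m\in\Lambda_{L''}(g)=\Lambda_{L''}(\gamma g)$ for every $\gamma\in\Gamma$. This says that $(\gamma\mu\gamma^{-1},1)\in L''$ for every $\gamma\in\Gamma$. A knot group is generated by the conjugates of its meridian, so $L\subset L''$.
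\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Suppose first that $|\Delta_{K',n}|=|\Delta_{K,n}|$ on the unit circle for all $n\ge n_0$. By Propositions \ref{p:recover} and \ref{p:knots}, the complement of $K$ covers that of $K'$ and has the same volume. So the complements are isometric. By the theorem of Gordon and Luecke \cite{GLu}, $K'$ is $K$ or its mirror image.

It remains to show that finitely many $n$ suffice. If not, there are hyperbolic knots $K_j$, different from $K$ and its mirror image, with $|\Delta_{K_j,n}|=|\Delta_{K,n}|$ on the unit circle for $n_0\le n\le j$. By the previous paragraph, each complement occurs only finitely often. So we may assume that the complements $X_j$ of the $K_j$ are pairwise non-isometric.

Let $M$ be the complement of $K$. List the parameters of the primitive classes of $X_j$ as $q_{j,1},q_{j,2},\dots$, in order of non-increasing modulus. Letting $\zeta\to1$ in \eqref{e:ratio} gives, for each fixed $n\ge n_0$ and all large $j$,
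\begin{equation}\label{e:lim}
\prod_{i=1}^\infty|1-q_{j,i}^n|=\exp\Big(\frac{2n}\pi\big(\Vol(X_j)-\Vol(M)\big)\Big)\prod_{[\gamma]}|1-\q_\gamma^n|,
\end{equation}
where $[\gamma]$ runs over the primitive classes of $M$. By \eqref{e:tail}, the left side is at most $\exp(3C_0\Vol(X_j))$. Taking one $n$ with $2n/\pi>3C_0$ shows that the volumes of the $X_j$ are bounded.

By the theorem of J{\o}rgensen and Thurston \cite{Th}, only finitely many hyperbolic 3-manifolds have bounded volume and no closed geodesic shorter than a given positive number. Hence $|q_{j,1}|\to1$. Pass to a subsequence such that $\Vol(X_j)\to v$ and $q_{j,i}\to q_i$ for every $i$. Lemma \ref{l:count} gives $|q_{j,i}|\le Ci^{-1/2}$, with $C$ independent of $j$. So there is $b\ge1$ with $|q_i|=1$ for $i\le b$ and $|q_i|<1$ for $i>b$, and we may pass to the limit in \eqref{e:lim}. Putting $a=\frac2\pi(v-\Vol(M))$, we get
\[
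Q(n):=\prod_{i=1}^b|1-q_i^n|=e^{an}\,\frac{\prod_{[\gamma]}|1-\q_\gamma^n|}{\prod_{i>b}|1-q_i^n|}\qquad\text{for all }n\ge n_0.
\]
In particular $Q(n_0)>0$, and $Q(n)=e^{an}(1+o(1))$ as $n\to\infty$.

Choose integers $n_k\to\infty$ with $q_i^{n_k}\to1$ for all $i\le b$. Then $Q(n_k)\to0$, which forces $a<0$, and so $Q(n)\to0$. But $Q(n_k+n_0)\to Q(n_0)>0$. This contradiction proves Theorem \ref{t:main}. \qed

\medskip
The same propositions give a statement about length spectra alone.

\begin{corollary}
Let $K$ and $K'$ be hyperbolic knots. Suppose that, for every $d\ge1$, the $d$-fold cyclic covers of their complements have the same complex length spectrum, counted with multiplicity. Then $K'$ is $K$ or its mirror image.
\end{corollary}

\begin{proof}
In the $d$-fold cover, count the $m$-th power of a primitive class with weight $1/m$. The total weight of the classes with parameter $q$ is then $d\sum_{d\mid k}w(q,k)$. For fixed $q$, the function $w(q,\cdot)$ is even and finitely supported. So these sums determine it: first take $d$ large to find $w(q,0)$, and then use descending induction on $d$. Hence $S(\Gamma,\phi)=S(\Gamma',\phi')$. By Proposition \ref{p:knots} each complement covers the other, so they are isometric, and \cite{GLu} applies.
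\end{proof}

\end{document}
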